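\documentclass[10pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{para}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Ored}{\widetilde{\mathcal{O}}}
\newcommand{\Obar}{\overline{\mathcal{O}}{}^{\times}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\dia}{\diamondsuit}
\newcommand{\an}{\mathrm{an}}
\newcommand{\et}{\text{\rm\'et}}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spa}{Spa}
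\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}

\title{Obstructions to Algebraic Tilts of Curves and Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Toric varieties and abelian varieties over $\mathbb{C}_p$ admit perfectoid covers whose tilts are limits of algebraic varieties in characteristic $p$. We prove that a curve of genus at least two admits no such cover, whatever ramification is allowed, and that a normal subvariety of an abelian variety admits one only if it is a translate of an abelian subvariety. The main step is an analogue of the Bloch--Ochiai theorem for tilts. Using geometric Sen operators, we also prove that no pro-finite-\'etale cover of a compact Shimura variety of positive dimension has an algebraic tilt. Finally, we show that the tilt of a connected perfectoid Siegel variety of genus at least two has no non-constant morphism to a projective space.
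\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{para}
Let $C$ be a complete algebraically closed extension of $\QQ_p$ with tilt $C^\flat$. Scholze \cite[\S8]{Sch12} constructed a perfectoid cover of a toric variety over $C$ whose tilt is the perfection of a toric variety over $C^\flat$. For an abelian variety $A$, the cover $\varprojlim_{[p]}A$ is perfectoid \cite{BGH}. When $C=\mathbb{C}_p$, its tilt is the corresponding cover of an abelian variety over $C^\flat$, by work of Heuer and Wear (\cite[\S\S4--5]{Wea}, cf.\ \cite{HeuU}). These two constructions underlie the proofs of the weight-monodromy conjecture for complete intersections in toric and abelian varieties \cite{Sch12,Wea}. In both proofs only the ambient variety is tilted to an algebraic object, and the subvariety has to be approximated.

This raises two questions, which are implicit in these works rather than stated there. Does every smooth projective variety have a perfectoid cover with algebraic tilt? Do the perfectoid covers that occur in nature, such as universal covers of curves \cite{BGH} and Shimura varieties of infinite level \cite{Sch15}, have algebraic tilts? For the second question there is positive evidence on open subspaces: tilts of neighbourhoods of the ordinary locus are described by perfected modular and Igusa varieties \cite{Sch15,HeuC}. We answer both questions negatively.
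\end{para}

\begin{para}\label{para:tower}
Let $F$ be $C$ or $C^\flat$. A \emph{tower over $F$} is an inverse system $(V_i)$ of normal projective varieties over $F$ with finite surjective transition maps, indexed by a directed set with a least element $0$. It is \emph{\'etale} if its transition maps are. Its \emph{limit} is the diamond $\varprojlim V_i^\dia$ over $\Spd C=\Spd C^\flat$. For $F=C^\flat$, this is the perfectoid space obtained as the limit of the perfections of the $V_i^\an$.

We say that a tower over $C$ \emph{has an algebraic tilt} if its limit is isomorphic to the limit of a tower over $C^\flat$. A normal projective variety $X$ over $C$ is \emph{tiltable} if some tower with $V_0=X$ has an algebraic tilt. We put no condition on the degrees or the ramification of either tower, and we do not assume that they are Galois.
\end{para}

\begin{thm}[cf.\ \ref{thm:albanese}]\label{thm:albanese-intro}
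Let $X$ be a tiltable variety and $X'$ a connected finite \'etale cover of $X$. Then the image of any morphism from $X'$ to an abelian variety is a translate of an abelian subvariety.
\end{thm}

Together with the constructions recalled above, this gives a complete answer in two cases.

\begin{cor}
A smooth projective curve over $\mathbb{C}_p$ is tiltable if and only if its genus is at most one. A normal closed subvariety of an abelian variety over $\mathbb{C}_p$ is tiltable if and only if it is a translate of an abelian subvariety.
\end{cor}

Every member of a tower with algebraic tilt is tiltable. Hence neither the universal cover of a curve of genus at least two nor the tower of compactified modular curves $X(p^n)$ has an algebraic tilt.

The key to \ref{thm:albanese-intro} is that a tilt behaves, with respect to abelian varieties in characteristic $p$, like an entire curve in the theorem of Bloch and Ochiai \cite{Och}.

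\begin{thm}[cf.\ \ref{thm:bloch}]
Let $Z$ be the limit of a tower over $C$, and $B$ an abelian variety over $C^\flat$. For any morphism $Z\to B^\dia$, the Zariski closure of its image is a translate of an abelian subvariety.
\end{thm}

Its proof compares the morphism with its conjugates by small elements of an absolute Galois group. They differ by translations, so the morphism becomes invariant modulo the stabilizer of its image. It then descends to a variety in characteristic $0$, where it has to be constant.

\begin{para}
A Shimura variety may have no \'etale cover that maps non-trivially to an abelian variety. In that case we replace the translations by the geometric Sen map, which embeds the tangent bundle into a trivial bundle at infinite level. This canonical map with values in the Lie algebra was constructed by He \cite{He} and by Rodr\'iguez Camargo \cite{RCa}, following Pan \cite{Pan}. It was computed for Shimura varieties in \cite{RCb}.
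\end{para}

\begin{thm}[cf.\ \ref{thm:etale}, \ref{cor:shimura}]
Let $X$ be a connected component of a compact Shimura variety of neat level and positive dimension over $C$. Then no \'etale tower with $V_0=X$ has an algebraic tilt.
\end{thm}

The congruence subgroup property gives a stronger conclusion.

\begin{thm}[cf.\ \ref{thm:constant}, \ref{cor:siegel}]\label{thm:siegel-intro}
Let $Z$ be a connected component of the minimally compactified Siegel variety of genus $g\geq2$ and infinite level at $p$ over $C$. Then every morphism from the tilt of $Z$ to a projective space over $C^\flat$ is constant.
\end{thm}

By contrast, $Z$ itself has a non-constant morphism to a projective variety over $C$, namely the Hodge--Tate period map \cite{Sch15}.

\begin{para}
Our treatment of line bundles, through units modulo principal units and the logarithm, follows Heuer \cite{HeuL}, who computed Picard groups of perfectoid covers with good reduction. The rigidity statements \ref{prop:translation} and \ref{prop:rigidity} are analogues of the classical rigidity of dominant maps to varieties of general type \cite{KO}. Theorem \ref{thm:siegel-intro} is related to Deligne's theorem \cite{Del} that the universal central extension of $\mathrm{Sp}_{2g}(\mathbb{R})$ is not residually finite over $\mathrm{Sp}_{2g}(\ZZ)$: in both cases a Chern class survives in a tower of covers.

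Our results concern exact tilts. They do not restrict the approximation method of \cite{Sch12,Wea}. We also do not decide whether a K3 surface, or a simply connected variety of general type, can be tiltable.
\end{para}

\begin{para}
Section \ref{sec:notation} fixes the notation. In section \ref{sec:functions}, we reduce functions and line bundles on a tower to special fibres, where the two characteristics can be compared. Section \ref{sec:descent} gives a criterion for a morphism to descend to finite level. We apply it to abelian varieties in section \ref{sec:abelian}, and combine it with Sen operators in section \ref{sec:sen}. Siegel varieties are treated in section \ref{sec:siegel}.
\end{para}

\section{Notation and Conventions}\label{sec:notation}

\begin{para}
Each of the letters $F$ and $F'$ stands for $C$ or $C^\flat$. We write $F^\circ$ for the valuation ring, $\fm_F$ for its maximal ideal, and $k$ for the common residue field. We put $\varpi=p$ in $C$ and $\varpi=p^\flat$ in $C^\flat$. We fix a prime $\ell\neq p$, identify the $\ell$-power roots of unity of $C$, $C^\flat$ and $k$, and omit $\ell$-adic Tate twists. Varieties are integral and separated. A \emph{model} of a projective variety over $F$ is a flat projective $F^\circ$-scheme with that generic fibre.

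All diamonds and their morphisms are over $\Spd C=\Spd C^\flat$. A \emph{classical point} of a diamond $Z$ is a morphism $\Spd C\to Z$, and $Z(C)$ is the set of such points. Thus $V^\dia(C)=V(F)$ for a variety $V$ over $F$. A morphism is \emph{constant} if it factors through a classical point.
\end{para}

\begin{para}
On the v-site of $\Spd C$, we have the two structure sheaves $\cO_C$ and $\cO_{C^\flat}$. We write $\cO_F^+$ for the integral subsheaves and put $\cO_F^{++}=\fm_F\cO_F^+$. The sheaves
\[
\cO^+/\varpi=\cO_F^+/\varpi,\qquad \Ored=\cO_F^+/\cO_F^{++},\qquad \Obar=\cO_F^\times/(1+\cO_F^{++})
\]
do not depend on $F$, the identifications being given by $x\mapsto x^\sharp$. The units of $\Ored$ form a subsheaf of $\Obar$. We use the same symbols for the analogous sheaves on the \'etale site of a rigid space. As $1+\cO_F^{++}$ is uniquely $\ell$-divisible, Kummer theory defines a map
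\[
c:H^1(-,\Obar)\longrightarrow H^2(-,\ZZ_\ell).
\]
It sends the class of a line bundle, of either characteristic, to its first Chern class.
\end{para}

\begin{para}\label{para:facts}
Let $Z$ be the limit of a tower $(V_i)$ over $F$. We use the following standard facts.
\begin{enumerate}
\item The diamond $Z$ is spatial and $|Z|=\varprojlim|V_i^\an|$. Quasi-compact open subsets, finite \'etale covers and morphisms between such covers descend to finite level, and \'etale cohomology commutes with the limit \cite[11.22, 11.23, 14.9]{Sch17}. The finite \'etale covers and the $\ell$-adic cohomology of $V_i^\dia$ are those of $V_i$ (\cite[15.6]{Sch17}, \cite[\S3.7]{Hub}).
\item The restriction of $\cO^+/\varpi$ to $Z_\et$ is the inverse image of the corresponding sheaf on $(V_i^\an)_\et$; both have stalk $L^+/\varpi$ at a geometric point $\Spa(L,L^+)$ (cf.\ \cite[\S2]{HeuL}). The same then holds for $\Ored$.
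\item A quasi-compact morphism of diamonds which is surjective on topological spaces is a v-cover \cite[12.11]{Sch17}.
\end{enumerate}
The space $|Z|$ is connected and the maps $Z(C)\to V_i(F)$ are surjective. By (1), every non-empty open subset of $|Z|$ contains a classical point. Perfectoid spaces are reduced, so a morphism from $Z$ to a variety factors through the Zariski closure of the image of $Z(C)$. In particular, two such morphisms which agree on $Z(C)$ are equal.
\end{para}

\section{Functions and Line Bundles on Towers}\label{sec:functions}

In this section, $Z$ is the limit of a tower $(V_i)$ of dimension $d$ over $F$.

\begin{lem}\label{lem:model}
Suppose given finitely many quasi-compact open subsets of $Z$ and finitely many sections of $\Ored$ over them. Then there are $i$, $r\geq0$ and a model $\cV$ of $V_i$ such that the open subsets come from open subsets of $\cV_k$, and the $p^r$-th powers of the sections come from regular functions on them. Any finite set of polynomial relations over $\FF_p$ between the sections can be required to hold on $\cV_k$.
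\end{lem}

\begin{proof}
By \ref{para:facts}, the data descend to the \'etale site of some $V_i^\an$. Let $s$ be a section of $\Ored$ over a quasi-compact open subset, and let $x$ be a point of it, with valued residue field $(L,L^+)$. The germ of $s$ at $x$ is determined by its value at a geometric point over the rank one generalization of $x$. This value is a Galois-invariant element of the algebraic closure of $L^\circ/L^{\circ\circ}$, and it lies in a valuation ring extending $L^+/L^{\circ\circ}$. Hence some $p^r$-th power of it belongs to $L^+/L^{\circ\circ}$. The latter ring is the stalk at $x$ of the sheaf $\cO^+/\cO^{++}$ formed in the analytic topology. By quasi-compactness, $s^{p^r}$ is a section of that sheaf for large $r$.

The locally ringed space $(|V_i^\an|,\cO^+)$ is the limit of the formal completions of the admissible blow-ups of any one model \cite[2.22]{Sch12}. These blow-ups are again models. Therefore $(|V_i^\an|,\cO^+/\cO^{++})$ is the limit of their special fibres, and the lemma follows.
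\end{proof}

\begin{prop}\label{prop:liouville}
We have $H^0(Z,\cO_{F'}^+/\varpi^n)=F'^\circ/\varpi^n$ for all $n\geq1$. In particular, $H^0(Z,\cO_{F'})=F'$, and every morphism from $Z$ to an affinoid rigid space over $F'$ is constant.
\end{prop}

\begin{proof}
The special fibre of a model is proper and connected, and $\Ored$ is reduced. Thus $H^0(Z,\Ored)=k$ by \ref{lem:model}.

Let $s\in H^0(Z,\cO^+/\varpi)$. After subtracting a constant, we may assume that $s$ vanishes at a classical point $z$. By \ref{para:facts}, $s$ is represented by analytic functions on finitely many affinoids forming an \'etale covering of some $V_i^\an$. The largest of their supremum norms is $|\lambda|$ for some $\lambda\in F^\circ$. Suppose that $s\neq0$. Then $|\lambda|>|\varpi|$, so the functions divided by $\lambda$ glue to a section of $\Ored$. This section is non-zero and vanishes at $z$, which is impossible. This proves the case $n=1$.

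The general case follows by induction from the exact sequences
\[
0\to\cO^+/\varpi\to\cO_{F'}^+/\varpi^{n+1}\to\cO_{F'}^+/\varpi^n\to0.
\]
For the last assertions, take the limit over $n$ and invert $\varpi$.
\end{proof}

\begin{prop}\label{prop:degree}
Let $f:Z\to(\PP^N_{F'})^\dia$ be a morphism. There exist $i$, $r\geq0$, an ample line bundle $H$ on $V_i$ and a class $\alpha\in H^1_\et(V_i^\an,\Obar)$ with the following properties. The pullback of $\alpha$ to $Z$ is the class of $f^*\cO(p^r)$, and
\begin{equation}\label{eq:degree}
c(\alpha)^e\cdot c_1(H)^{d-e}\neq0\quad\text{in }H^{2d}(V_i,\QQ_\ell)
\end{equation}
in each of the following cases:
\begin{enumerate}
\item $e=1$ and $f$ is not constant;
\item $f(Z(C))$ contains all $F'$-points of a closed subvariety of dimension $e$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U_a\subseteq Z$ be the inverse image of the affinoid $\{|x_b|\leq|x_a|\text{ for all }b\}$, and let $s_{ab}\in\Ored(U_a)$ be the reduction of $f^*(x_b/x_a)$. We have $s_{aa}=1$. The locus where $s_{ab}$ is invertible is $U_a\cap U_b$, and there $s_{ab}s_{bc}=s_{ac}$. By \ref{lem:model}, the sections $s_{ab}^{p^r}$ therefore define a morphism
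\[
\bar f:\cV_k\longrightarrow\PP^N_k
\]
for some model $\cV$ of some $V_i$. Let $\alpha$ be the class of the transition functions of $\bar L=\bar f^*\cO(1)$, and let $H$ be relatively ample on $\cV$. The first assertion holds by construction.

In both cases the image of $\bar f$ has dimension at least $e$. Indeed, if $\bar f$ is constant, then $U_a=Z$ for some $a$, and $f$ is constant by \ref{prop:liouville}. In case (2), the image of $\bar f$ contains the image, under the $p^r$-th power map on coordinates, of the reduction of the given subvariety. This reduction has dimension $e$.

By compatibility of the Kummer sequences, $c(\alpha)$ is the image of $c_1(\bar L)$ under the specialization map $H^*(\cV_k,\QQ_\ell)\to H^*(V_i,\QQ_\ell)$. This map respects cup products. It also respects traces, since $\cV$ is flat and proper \cite[XVIII.2.9]{SGA4}. So the trace of \eqref{eq:degree} is the intersection number $(\bar L^e\cdot H^{d-e})$ on $\cV_k$. Every irreducible component contributes a non-negative integer to it, and a component whose image has dimension at least $e$ contributes a positive one.
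\end{proof}

\begin{cor}\label{cor:top}
Let $V$ be a normal projective variety over $F$, and $W$ a projective variety of dimension $e$ over $F'$. If $g:V^\dia\to W^\dia$ is surjective on classical points, then $g^*$ is injective on $H^{2e}(W,\QQ_\ell)$. If moreover $W$ is smooth, then $g^*$ is injective on $H^*(W,\QQ_\ell)$.
\end{cor}

\begin{proof}
Embed $W$ in a projective space and apply \ref{prop:degree}(2) to the constant tower $V$. We find that $g^*$ does not kill the generator $c_1(\cO(1))^e$ of $H^{2e}(W,\QQ_\ell)$. The second assertion follows by Poincar\'e duality on $W$.
\end{proof}

\section{Descent to Finite Level}\label{sec:descent}

The following lemma is the source of the asymmetry between the two characteristics.

\begin{lem}\label{lem:finite-level}
Let $V$ be a normal projective variety over $C$, and $W$ a variety over $C^\flat$. Then every morphism $V^\dia\to W^\dia$ is constant.
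\end{lem}

\begin{proof}
It suffices to prove that $\cO_{C^\flat}(U^\dia)=C^\flat$ for every connected affinoid open subset $U\subseteq V^\an$. Since $U$ is normal, $\cO_C(U^\dia)=\cO(U)$ by \cite[10.2.3]{SW}, and this ring is a Noetherian domain. A section of $\cO_{C^\flat}$ is thus a sequence $(h_n)$ in $\cO(U)$ with $h_{n+1}^p=h_n$.

If $h_0$ vanishes at a classical point, then it lies in every power of the corresponding maximal ideal, and the sequence is zero. Otherwise the $h_n$ are units. Choose a closed unit polydisc in $U$, centred at a smooth classical point $x$. After dividing by an element of $C^\flat$, we may assume that $h_n(x)=1$ for all $n$. Being a unit, $h_n$ satisfies $|h_n-1|<1$ on the polydisc. Hence $|h_n-1|\leq|p|$ on the concentric polydisc of radius $|p|$. There $h_m=h_{m+n}^{p^n}$ tends to $1$ as $n\to\infty$. So $h_m=1$ on a non-empty open subset, and therefore on $U$.
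\end{proof}

\begin{para}\label{para:absolute}
Let $Z$ be the limit of a tower $(V_i)$ over $F$. Fix an algebraic closure $\Omega$ of $\bigcup_iF(V_i)$. The normalizations of $V_0$ in the finite subextensions of $\Omega/F(V_0)$ form a tower, whose limit we denote by $V^+$. The map $V^+\to Z$ is a v-cover and is surjective on classical points. For a morphism $f$ with source $Z$, we write $f^+$ for its pullback to $V^+$.

The profinite group $G_i=\mathrm{Aut}(\Omega/F(V_i))$ acts continuously on $V^+$. Since $V_i$ is normal, it acts transitively on the geometric fibres of $V^+\to V_i^\dia$. By \ref{para:facts}(3), we obtain a v-cover
\begin{equation}\label{eq:relation}
\underline{G_i}\times V^+\longrightarrow V^+\times_{V_i^\dia}V^+.
\end{equation}

The members of the tower defining $V^+$ which are \'etale over some $V_i$ form an intermediate tower, with limit $\widetilde Z$. By \ref{para:facts}(1), $\widetilde Z\to Z$ is a connected pro-finite-\'etale cover, and every finite \'etale cover of $\widetilde Z$ splits. It is thus the universal cover of $Z$. Up to isomorphism, it depends only on the diamond $Z$.
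\end{para}

\begin{lem}\label{lem:descent}
Let $W$ be a variety over $F'$, and $f:Z\to W^\dia$ a morphism.
\begin{enumerate}
\item Let $D$ be an open neighbourhood of the diagonal in $(W\times W)^\an$. Then $(f^+,f^+\circ\gamma)$ factors through $D$ for all $\gamma$ in some open subgroup of $G_0$.
\item If $f^+$ is invariant under an open subgroup of $G_0$, then $f$ factors through some $V_i^\dia$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The inverse image of $D$ in $|\underline{G_0}\times V^+|=G_0\times|V^+|$ is open and contains the quasi-compact subset $\{1\}\times|V^+|$.

(2) The stabilizer of $f^+$ is open and contains $\bigcap_iG_i$. By compactness, it contains some $G_i$. The two pullbacks of $f^+$ to $\underline{G_i}\times V^+$ then agree at every point, so they are equal. By \eqref{eq:relation} and v-descent, $f^+$ factors through $V_i^\dia$. Since $V^+\to Z$ is a v-cover, so does $f$.
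\end{proof}

\section{Morphisms to Abelian Varieties}\label{sec:abelian}

\begin{prop}\label{prop:translation}
Let $Z$ be the limit of a tower $(V_i)$ over $F$, let $A$ be an abelian variety over $F'$, and let $f:Z\to A^\dia$ be a morphism. Let $W$ be the Zariski closure of $f(Z(C))$, and $S\subseteq A$ its reduced stabilizer. Then $Z\to(A/S)^\dia$ factors through some $V_i^\dia$.
\end{prop}

\begin{proof}
Fix an affinoid neighbourhood of $0$ in $A^\an$. By \ref{lem:descent}(1), the difference $f^+\circ\gamma-f^+$ factors through it for all $\gamma$ in an open subgroup of $G_0$. By \ref{prop:liouville} applied to $V^+$, this difference is a constant $a_\gamma\in A(F')$. As $\gamma$ permutes $V^+(C)$, translation by $a_\gamma$ preserves $f^+(V^+(C))=f(Z(C))$. Hence $a_\gamma\in S(F')$. The composite $V^+\to(A/S)^\dia$ is therefore invariant under an open subgroup, and \ref{lem:descent}(2) applies.
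\end{proof}

\begin{thm}\label{thm:bloch}
Let $Z$ be the limit of a tower over $C$, let $B$ be an abelian variety over $C^\flat$, and let $f:Z\to B^\dia$ be a morphism. Then the Zariski closure $W$ of $f(Z(C))$ is a translate of an abelian subvariety.
\end{thm}

\begin{proof}
Let $S$ be the reduced stabilizer of $W$. By \ref{prop:translation} and \ref{lem:finite-level}, the map $Z\to(B/S)^\dia$ is constant. Thus $W$ is a single coset of $S$. It is connected because $Z$ is, so $S$ is an abelian subvariety.
\end{proof}

This constrains the varieties in characteristic $p$ which occur in an algebraic tilt. To transport the constraint to characteristic $0$, we use \ref{prop:translation} a second time, with the two fields exchanged.

\begin{thm}\label{thm:albanese}
Let $X$ be a tiltable variety over $C$.
\begin{enumerate}
\item Every connected finite \'etale cover $X'$ of $X$ is tiltable.
\item The image of any morphism from $X$ to an abelian variety $A$ is a translate of an abelian subvariety.
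\end{enumerate}
\end{thm}

\begin{proof}
Write $Z=\varprojlim X_i^\dia=\varprojlim Y_j^\dia$, where $(X_i)$ is a tower over $C$ with $X_0=X$ and $(Y_j)$ is a tower over $C^\flat$.

(1) A connected component of $X'^\dia\times_{X^\dia}Z$ is the limit of a compatible system of components of the $X'\times_XX_i$. It is finite \'etale over $Z$, so by \ref{para:facts}(1) it is also the limit of a tower over $C^\flat$.

(2) Let $W\subseteq A$ be the image. After dividing by its stabilizer, we may assume that this stabilizer is trivial, and we must show that $W$ is a point. After a translation, and replacing $A$ by an abelian subvariety, we may also assume that $W$ contains $0$ and generates $A$. By \ref{prop:translation} for the tower $(Y_j)$, the map $Z\to W^\dia$ factors through
\[
g:Y^\dia\longrightarrow W^\dia\subseteq A^\dia
\]
for some $Y=Y_j$. We have $g(Y(C^\flat))=W(C)$.

We claim that $g^*:H^1(A,\QQ_\ell)\to H^1(Y,\QQ_\ell)$ is injective. For large $n$ the sum map $W^n\to A$ is surjective, so the induced morphism $g_n:(Y^n)^\dia\to A^\dia$ is surjective on classical points. By \ref{cor:top}, $g_n^*$ is injective. On $H^1$ we have $g_n^*=\sum_{m=1}^n\mathrm{pr}_m^*\circ g^*$, which proves the claim.

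Let $a:Y\to B$ be an Albanese morphism, where $B$ is the dual of the abelian variety $(\Pic^0_Y)_{\mathrm{red}}$. By the Kummer sequence, it induces an isomorphism on $H^1(-,\QQ_\ell)$. Its image contains $0$ and generates $B$. By \ref{thm:bloch}, applied to the tower $(X_i)$ and the morphism $Z\to Y^\dia\to B^\dia$, the map $a$ is surjective. By \ref{cor:top}, the cup product
\[
\textstyle\bigwedge^*H^1(Y,\QQ_\ell)=H^*(B,\QQ_\ell)\longrightarrow H^*(Y,\QQ_\ell)
\]
is injective. Together with the claim, this shows that $g^*$ is injective on $H^*(A,\QQ_\ell)=\bigwedge^*H^1(A,\QQ_\ell)$. But $g^*$ factors through $H^*(W,\QQ_\ell)$. Looking at the degree $2\dim A$, we get $W=A$. The stabilizer of $W$ is trivial, so $W$ is a point.
\end{proof}

In particular, tilting does not commute with absolute integral closure.

\begin{cor}
Let $V$ be a normal projective variety of dimension $d\geq1$ over $C$. The tower of all normalizations of $V$ in the finite subextensions of an algebraic closure of $C(V)$ has no algebraic tilt.
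\end{cor}

\begin{proof}
Let $T$ be a smooth projective curve of genus two. Choose finite surjections $V\to\PP^d$ and $T^d\to\PP^d$. The normalization of a $d$-dimensional component of $V\times_{\PP^d}T^d$ is a member of the tower. It maps onto $T^d\subseteq\mathrm{Jac}(T)^d$, so it is not tiltable by \ref{thm:albanese}.
\end{proof}

\section{Rigidity via Geometric Sen Operators}\label{sec:sen}

\begin{para}\label{para:sen}
Let $X$ be a smooth projective variety over $C$, and $X_\infty\to X^\dia$ a connected pro-\'etale torsor under a compact $p$-adic analytic group $K$ with Lie algebra $\fg$. Fix a basis of $\ZZ_p(1)$. By \cite[3.3.4]{RCa}, there is on $X_\infty$ a canonical $K$-equivariant $\cO_C$-linear map
\[
\sigma:T_X\otimes_{\cO_X}\cO_C\longrightarrow\fg\otimes_{\QQ_p}\cO_C,
\]
the \emph{geometric Sen map}. It is functorial in the torsor. Its image at a classical point $x$ is an abelian subalgebra $\fn_x$ of $\fg_C=\fg\otimes_{\QQ_p}C$. We consider the following condition.
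\begin{itemize}
\item[($\ast$)] The Lie algebra $\fg$ is semisimple, and $\sigma$ is locally split injective.
\end{itemize}
The intersection of all the $\fn_x$ is stable under $K$, so it is an abelian ideal of $\fg_C$. Under ($\ast$) it is zero. We can then choose finitely many points $x_1,\dots,x_m\in X_\infty(C)$ with
\begin{equation}\label{eq:intersection}
\fn_{x_1}\cap\dots\cap\fn_{x_m}=0.
\end{equation}
\end{para}

\begin{prop}\label{prop:rigidity}
Assume {\rm($\ast$)}. Let $Z$ be the limit of a tower $(V_i)$ over $F$, and $f:Z\to X^\dia$ a morphism. Suppose that $f^+$ lifts to a morphism $h:V^+\to X_\infty$ which is surjective on classical points. Then $f$ factors through some $V_i^\dia$.
\end{prop}

\begin{proof}
Embed $X$ in $\PP^N_C$, and let $\dist$ be the chordal distance on classical points. Let $U_a\subseteq X^\an$ be the affinoid on which the $a$-th homogeneous coordinate has maximal absolute value. The corresponding affine coordinates define a closed immersion $t_a$ of $U_a$ into the unit polydisc. If $x\in U_a$ and $\dist(x,y)\leq|p|$, then $y\in U_a$ and $\dist(x,y)=|t_a(y)-t_a(x)|$.

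The differential of $t_a$ identifies $T_X|_{U_a}$ with a direct summand of $\cO_{U_a}^N$. The resulting norm on $T_xX$ does not depend on $a$. Choose a projection $\pi_a:\cO_{U_a}^N\to T_X|_{U_a}$, and put
\[
\delta_a(x,y)=\pi_a(x)\bigl(t_a(y)-t_a(x)\bigr)\in T_xX.
\]
This depends analytically on $(x,y)$. We norm $\fg_C$ by a basis of $\fg$. We write $\ll$ for an inequality up to a constant which depends only on these choices and on $\sigma,x_1,\dots,x_m$. Apply Taylor's formula to the equations of $U_a$ and to the changes of coordinates. For $\dist(x,y)\leq|p|$, it gives
\begin{equation}\label{eq:taylor}
\begin{aligned}
|\delta_a(x,y)-(t_a(y)-t_a(x))|&\ll\dist(x,y)^2&&\text{if }x\in U_a,\\
|\delta_a(x,y)-\delta_b(x,y)|&\ll\dist(x,y)^2&&\text{if }x\in U_a\cap U_b.
\end{aligned}
\end{equation}
By ($\ast$) and the quasi-compactness of $X_\infty$, we also have
\begin{equation}\label{eq:sen-norm}
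|w|\ll|\sigma_x(w)|\ll|w|
\end{equation}
for all $x\in X_\infty(C)$ and all tangent vectors $w$ at the image of $x$.

For $\gamma\in G_0$, put
\[
\rho=\rho(\gamma)=\sup_{z\in V^+(C)}\dist\bigl(f^+(z),f^+(\gamma z)\bigr).
\]
By \ref{lem:descent}(1), $\rho(\gamma)$ tends to $0$ as $\gamma$ tends to $1$. Suppose that $\gamma$ is close to $1$ and that $\rho>0$. On $(f^+)^{-1}(U_a)$, consider the section
\[
v_a=(h^*\sigma)\bigl(\delta_a(f^+,f^+\circ\gamma)\bigr)
\]
of $\fg\otimes\cO_C$. By \eqref{eq:taylor} and \eqref{eq:sen-norm}, we have $|v_a|\ll\rho$ and $|v_a-v_b|\ll\rho^2$ at classical points. As classical points are dense, the same bounds hold everywhere after enlarging the constants. Thus the $v_a$ glue to a global section of $(\cO_C^+/p^n)^{\dim\fg}$, for an integer $n$ with $|p^n|\ll\rho^2$. By \ref{prop:liouville}, there is a vector $v\in\fg_C$ such that
\[
|v_a-v|\ll\rho^2\quad\text{for all }a.
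\]

Evaluate this inequality at classical points of $V^+$ above $x_1,\dots,x_m$. We see that the image of $v$ in each $\fg_C/\fn_{x_j}$ has norm $\ll\rho^2$. By \eqref{eq:intersection}, $|v|\ll\rho^2$. Hence $|v_a|\ll\rho^2$ for all $a$. By \eqref{eq:sen-norm} and \eqref{eq:taylor}, we obtain $\rho\ll\rho^2$, which is impossible for small positive $\rho$.

So $\rho(\gamma)=0$, that is $f^+\circ\gamma=f^+$, for all $\gamma$ close to $1$. We conclude by \ref{lem:descent}(2).
\end{proof}

\begin{thm}\label{thm:etale}
Let $X$ be a smooth projective variety of dimension $d\geq1$ over $C$ with topological Euler characteristic $\chi(X)\neq0$. Assume that $X$ has a torsor satisfying the condition {\rm($\ast$)} of {\rm\ref{para:sen}}. Then no \'etale tower $(X_i)$ with $X_0=X$ has an algebraic tilt.
\end{thm}

\begin{proof}
Suppose that $Z=\varprojlim X_i^\dia=\varprojlim Y_j^\dia$ for a tower $(Y_j)$ over $C^\flat$. Since $(X_i)$ is \'etale, the universal cover $\widetilde Z$ is the universal cover $\widetilde X$ of $X^\dia$. By \ref{para:absolute} for the tower $(Y_j)$, we have morphisms
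\[
Y^+\longrightarrow\widetilde Z=\widetilde X\longrightarrow X_\infty
\]
which are surjective on classical points. By \ref{prop:rigidity}, the projection $Z\to X^\dia$ factors through a morphism $g:Y^\dia\to X^\dia$, for some $Y=Y_j$. This morphism is surjective on classical points.

Take a classical point of $\widetilde X$ and its images as base points. Let $\Pi=\pi_1(X)$, and let $\Delta\subseteq\Pi$ be the image of $\pi_1(Y)$. Then $g$ lifts to a pointed morphism
\[
g':Y^\dia\longrightarrow\widetilde X/\Delta.
\]
We claim that $g'$ is an isomorphism. Let $P\to Y^\dia$ be the pullback of the $\Delta$-torsor $\widetilde X\to\widetilde X/\Delta$. By the definition of $\Delta$, it is a limit of connected finite \'etale covers $P_\lambda$ of $Y$. The composite $\widetilde X\to Y^\dia\to\widetilde X/\Delta$ is a pointed morphism over $X^\dia$, so it is the natural projection. We thus obtain a section $s:\widetilde X\to P$ of $P\to\widetilde X$, which is a morphism over $Y^\dia$.

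View $\widetilde X=\widetilde Z$ as the limit of a tower over $C^\flat$. By \ref{para:facts}(1), each map $\widetilde X\to P_\lambda^\dia$ comes from a $Y$-morphism $Y'\to P_\lambda$, where $Y'$ is a member of that tower. This is a finite morphism between irreducible varieties of the same dimension, so it is surjective. Passing to the limit, $s$ is a v-cover. Being also a section, it is an isomorphism. Hence $P\to\widetilde X$ is an isomorphism, and so is $g'$ by v-descent. This proves the claim.

For an open subgroup $\Delta'\supseteq\Delta$ of $\Pi$, let $X_{\Delta'}$ be the corresponding cover of $X$. The claim gives
\begin{equation}\label{eq:colimit}
H^*(Y,\FF_\ell)=\varinjlim_{\Delta'}H^*(X_{\Delta'},\FF_\ell).
\end{equation}
Let $\eta$ be a generator of $H^{2d}(X,\ZZ_\ell)$. Its pullback to $X_{\Delta'}$ is divisible by $[\Pi:\Delta']$, and hence so is $g^*\eta$. By \ref{cor:top}, $g^*\eta$ is a non-torsion element of the finitely generated module $H^{2d}(Y,\ZZ_\ell)$. The $\ell$-adic valuation of $[\Pi:\Delta']$ is therefore bounded.

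It follows that, for $\Delta'$ small enough, the covers in \eqref{eq:colimit} have degree prime to $\ell$ over $X_{\Delta'}$. The transition maps are then injective, and we get
\[
[\Pi:\Delta']\cdot|\chi(X)|=|\chi(X_{\Delta'})|\leq\dim H^*(X_{\Delta'},\FF_\ell)\leq\dim H^*(Y,\FF_\ell).
\]
As $\chi(X)\neq0$, the subgroup $\Delta$ is open. So $g'$ identifies $Y^\dia$ with the diamond of a smooth projective variety of positive dimension over $C$. This contradicts \ref{lem:finite-level}.
\end{proof}

\begin{cor}\label{cor:shimura}
Let $X$ be a connected component of a compact Shimura variety of neat level and positive dimension over $C$. Then no \'etale tower $(X_i)$ with $X_0=X$ has an algebraic tilt.
\end{cor}

\begin{proof}
Let $\mathbf{G}$ be the group of the Shimura datum. The complex variety corresponding to $X$ is the quotient of a Hermitian symmetric domain by a torsion-free cocompact arithmetic subgroup $\Gamma\subseteq\mathbf{G}^{\mathrm{ad}}(\QQ)$. We have $\chi(X)\neq0$ by Hirzebruch's proportionality theorem \cite{Hir}.

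Let $K$ be the closure of $\Gamma$ in $\mathbf{G}^{\mathrm{ad}}(\QQ_p)$, and $X_\infty$ the associated connected $K$-torsor. By Borel's density theorem, $\Lie K$ is an ideal of $\Lie\mathbf{G}^{\mathrm{ad}}_{\QQ_p}$. So it is semisimple. By \cite[1.1.4]{RCb}, the geometric Sen map of the tower of infinite level at $p$ is the pullback, by the Hodge--Tate period map, of the inclusion of the bundle of nilpotent radicals into the trivial bundle $\Lie\mathbf{G}\otimes\cO$ on the flag variety. This inclusion remains locally split after projection to the adjoint Lie algebra. By functoriality, $X_\infty$ satisfies ($\ast$), and \ref{thm:etale} applies.
\end{proof}

\section{Application of the Congruence Subgroup Property}\label{sec:siegel}

\begin{para}
In this section, the cohomology of a diamond is its v-cohomology. Put $\cU=1+\cO_{C^\flat}^{++}$. There are exact sequences of v-sheaves (cf.\ \cite[\S2]{HeuL})
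\begin{gather}
1\longrightarrow\cU\longrightarrow\cO_{C^\flat}^\times\longrightarrow\Obar\longrightarrow1,\label{eq:units}\\
0\longrightarrow\QQ_p(1)\longrightarrow\cU\xrightarrow{\ u\mapsto\log u^\sharp\ }\cO_C\longrightarrow0.\label{eq:log}
\end{gather}
We denote by $\partial:H^1(-,\Obar)\to H^2(-,\cU)$ the connecting map of \eqref{eq:units}. We also use the primitive comparison theorem \cite[3.17]{Sch13}: for a proper variety $V$ over $C$, the natural map
\begin{equation}\label{eq:primitive}
H^q(V,\ZZ/p^m)\otimes_{\ZZ_p}C^\circ\longrightarrow H^q(V^\dia,\cO_C^+/p^m)
\end{equation}
is an almost isomorphism for all $q$ and $m$. In particular, $H^q(V^\dia,\cO_C)=H^q(V,\QQ_p)\otimes C$.
\end{para}

\begin{lem}\label{lem:curve}
Let $T$ be a smooth projective curve over $C$, and $\alpha\in H^1_\et(T^\an,\Obar)$. If $\partial\alpha=0$ in $H^2(T^\dia,\cU)$, then $c(\alpha)=0$.
\end{lem}

\begin{proof}
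On $T^\an_\et$, the logarithm gives an exact sequence $1\to\mu_{p^\infty}\to1+\cO^{++}\to\cO\to0$. As $H^2(T,\cO)=0$, the group $H^2_\et(T^\an,1+\cO^{++})$ is $p$-primary torsion. After multiplying $\alpha$ by a power of $p$, we may thus assume that it is the class of a line bundle $M$ on $T$.

The sequence $1\to\ZZ_p(1)\to\cO_{C^\flat}^\times\to\cO_C^\times\to1$ maps to \eqref{eq:units}. Hence $\partial\alpha$ is the image of the $p$-adic Chern class of $M$ under
\begin{equation}\label{eq:inject}
H^2(T^\dia,\QQ_p(1))\longrightarrow H^2(T^\dia,\cU).
\end{equation}
We claim that this map is injective. By \eqref{eq:log}, it suffices to show that $H^1(T^\dia,\cU)\to H^1(T^\dia,\cO_C)$ is surjective. The target is generated by the classes $\xi\otimes b$ with $\xi\in H^1(T,\ZZ_p)$ and $b\in C$. Choose $u\in1+\fm_{C^\flat}$ with $\log u^\sharp=b$. The image of $\xi$ under the homomorphism $\ZZ_p\to\cU$ sending $1$ to $u$ lifts $\xi\otimes b$. This proves the claim. Therefore $\deg M=0$, and $c(\alpha)=0$.
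\end{proof}

\begin{thm}\label{thm:constant}
Let $K$ be a compact $p$-adic analytic group with semisimple Lie algebra, and let $K=K_0\supseteq K_1\supseteq\cdots$ be open normal subgroups with trivial intersection. Let $Z$ be the limit of a tower $(V_n)$ over $C$ in which the $V_n\to V_0$ are compatibly Galois with groups $K/K_n$. Assume that
\begin{enumerate}
\item the tower is \'etale outside a closed subset of $V_0$ of codimension at least two;
\item there is an integer $a$ such that $p^a$ kills $\varinjlim_nH^1(V_n,\ZZ/p^m)$ for all $m$.
\end{enumerate}
Then every morphism $f:Z\to(\PP^N_{C^\flat})^\dia$ is constant.
\end{thm}

\begin{proof}
We first show that, for every $n$, the pullback from the quotient v-stack
\begin{equation}\label{eq:stack}
H^2([Z/\underline{K_n}],\cU)\longrightarrow H^2(Z,\cU)
\end{equation}
is injective. Consider the spectral sequence of the cover $Z\to[Z/\underline{K_n}]$, with
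\[
E_1^{i,j}=H^j(Z\times\underline{K_n}{}^i,\cU).
\]
It suffices to prove that $E_2^{2,0}=0$ and $E_1^{1,1}=0$.

By \ref{prop:liouville}, $E_1^{\bullet,0}$ is the complex of continuous cochains of $K_n$ with values in the $\QQ_p$-Banach space $1+\fm_{C^\flat}$, on which $K_n$ acts trivially. The module $\ZZ_p$ has a resolution by finite free $\ZZ_p[[K_n]]$-modules, so
\[
E_2^{2,0}=H^2_{\mathrm{cont}}(K_n,\QQ_p)\otimes_{\QQ_p}(1+\fm_{C^\flat}).
\]
By Lazard's theorem \cite[V.2.4.10]{Laz}, $H^2_{\mathrm{cont}}(K_n,\QQ_p)$ embeds into $H^2(\Lie K,\QQ_p)$. The latter group vanishes because $\Lie K$ is semisimple.

Put $Z'=Z\times\underline{K_n}$. It is a limit of finite disjoint unions of members of the tower. By (2) and \eqref{eq:primitive}, the groups $H^1(Z',\ZZ/p^m)$ and $H^1(Z',\cO_C^+/p^m)$ are killed by $p^{a+1}$ for all $m$. By \ref{prop:liouville}, the corresponding groups $H^0$ consist of the locally constant functions from $K_n$ to $\ZZ/p^m$ and to $C^\circ/p^m$. They form surjective systems in $m$. Taking the limit and inverting $p$, we obtain $H^1(Z',\QQ_p)=H^1(Z',\cO_C)=0$. By \eqref{eq:log}, $E_1^{1,1}=0$. So \eqref{eq:stack} is injective.

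Now suppose that $f$ is not constant. Let $\alpha\in H^1_\et(V_n^\an,\Obar)$ and $H$ be given by \ref{prop:degree}. On $Z$, the class $\alpha$ comes from the $\cO_{C^\flat}^\times$-torsor $f^*\cO(p^r)$. So $\partial\alpha$ vanishes on $Z$, and hence on $[Z/\underline{K_n}]$.

Let $T\subseteq V_n$ be a general complete intersection curve for a very ample multiple of $H$. By (1) and the normality of $V_n$, it is smooth and lies in the locus over which $Z$ is a $K_n$-torsor. Hence $T^\dia\to V_n^\dia$ lifts to $[Z/\underline{K_n}]$, and $\partial\alpha$ vanishes on $T^\dia$. By \ref{lem:curve}, $c(\alpha)|_T=0$. This contradicts \eqref{eq:degree} for $e=1$.
\end{proof}

\begin{cor}\label{cor:siegel}
Let $g\geq2$, and let $M\geq3$ be prime to $p$. Let $(V_n)$ be a compatible system of connected components of the minimal compactifications of the Siegel varieties of genus $g$ and principal level $Mp^n$ over $C$. Then every morphism from $\varprojlim V_n^\dia$ to a projective space over $C^\flat$ is constant. In particular, this tower has no algebraic tilt.
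\end{cor}

\begin{proof}
The tower is Galois with group $K=\mathrm{Sp}_{2g}(\ZZ_p)$. It is \'etale away from the boundary, which has codimension $g$. As $V_n$ is normal, $H^1(V_n,\ZZ/p^m)$ injects into $\Hom(\Gamma(Mp^n),\ZZ/p^m)$, where $\Gamma(Mp^n)\subseteq\mathrm{Sp}_{2g}(\ZZ)$ is the principal congruence subgroup. The group $\mathrm{Sp}_{2g}(\ZZ)$ has the congruence subgroup property \cite{BMS}. Therefore
\[
\varinjlim_n\Hom(\Gamma(Mp^n),\ZZ/p^m)=\Hom_{\mathrm{cont}}(K^p,\ZZ/p^m),
\]
where $K^p$ is the principal congruence subgroup of level $M$ in $\prod_{q\neq p}\mathrm{Sp}_{2g}(\ZZ_q)$. Each factor of $K^p$ has finite abelianization, and all but finitely many factors are perfect. So the right-hand side is killed by a power of $p$ independent of $m$, and \ref{thm:constant} applies.
\end{proof}

\end{document}
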